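\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{times,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\SB}{\mathcal{S}_B}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Mean divergence of Lagrange interpolation]{Lagrange interpolation on the sphere, the ball and the simplex diverges in the mean}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 41A05; Secondary 41A63, 33C55, 94A20}
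\keywords{Lagrange interpolation; Erd\H os--Tur\'an theorem; Spherical harmonics; Landau densities; Marcinkiewicz--Zygmund inequalities}

\begin{abstract}
We show that the Erd\H os--Tur\'an theorem has no analogue on the sphere, the ball or the simplex of dimension $d\ge2$. Whatever the nodes, some continuous function has Lagrange interpolants that are unbounded in $L^1$. The same holds for every linear method that reproduces polynomials from an asymptotically minimal number of samples.
\end{abstract}

\maketitle

\section{Introduction}\label{SecIntro}

Let $d\ge 2$ and let $M$ be the unit sphere $\Sp^d\subset\R^{d+1}$, the closed unit ball of $\R^d$, or the simplex $\{x\in\R^d: x_i\ge0,\ \sum x_i\le1\}$. We write $\PP_L$ for the space of restrictions to $M$ of the polynomials of total degree at most $L$, and $N_L$ for its dimension. We fix a finite measure $\mu$ on $M$ with an almost everywhere positive density with respect to the surface or Lebesgue measure. The space $C(M)$ carries the supremum norm.

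\begin{definition}
A triangular family $\Z=\{\Z(L)\}_{L\ge0}$ of finite subsets of $M$ is \textbf{unisolvent} if for every $L$ and every $f\in C(M)$ there is exactly one $\Lambda_Lf\in\PP_L$ that agrees with $f$ on $\Z(L)$.
\end{definition}

In this case $\#\Z(L)=N_L$. We ask whether the nodes can be chosen so that $\Lambda_Lf\to f$ in the mean for all continuous $f$. They cannot.

\begin{theorem}\label{teo1}
For every unisolvent family,
$$\lim_{L\to\infty}\|\Lambda_L\|_{C(M)\to L^1(\mu)}=\infty.$$
Hence $\sup_L\|\Lambda_Lf\|_{L^1(\mu)}=\infty$ for all $f$ in a dense $G_\delta$ subset of $C(M)$. For these functions $\Lambda_Lf$ does not converge in $L^p(\mu)$ for any $p\ge1$.
\end{theorem}

The obstruction comes from the number of nodes, and it affects other methods as well.

\begin{definition}
A \textbf{sampling operator} of degree $L$ on a finite set $Z\subset M$ is a map $Rf=\sum_{z\in Z}f(z)\ell_z$, with $\ell_z\in L^1(\mu)$, such that $RQ=Q$ for all $Q\in\PP_L$.
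\end{definition}

Lagrange interpolation, weighted least squares and hyperinterpolation are examples. Our main result, proved in section~\ref{SecProofs}, is the following.

\begin{theorem}\label{teo2}
For every $K>0$ there are $\e>0$ and $L_0$, depending also on $M$ and $\mu$, with this property. If $L\ge L_0$ and $R$ is a sampling operator of degree $L$ on $Z$ with $\|R\|_{C(M)\to L^1(\mu)}\le K$, then
$$\#Z\ge(1+\e)N_L.$$
\end{theorem}

In particular, one half of a weighted Marcinkiewicz--Zygmund inequality already forces oversampling.

\begin{corollary}\label{corMZ}
Let $K,\e,L_0$ be as above and $L\ge L_0$. If $w_z\ge0$, $\sum_{z\in Z}w_z\le1$ and
$$\|Q\|_{L^1(\mu)}\le K\Big(\sum_{z\in Z}w_z|Q(z)|^2\Big)^{1/2},\qquad Q\in\PP_L,$$
then $\#Z\ge(1+\e)N_L$.
\end{corollary}

It is known that any fixed rate of oversampling is enough, so Theorem~\ref{teo2} is sharp in this sense. Indeed, apply the theorem of J.~Batson, D.~Spielman and N.~Srivastava \cite{BSS} to a positive quadrature for $\mu$ that is exact on $\PP_{2L}$. It gives at most $\lceil(1+\e)N_L\rceil$ nodes, and weights, such that $\|Q\|_{L^2(\mu)}^2\le\sum w_z|Q(z)|^2\le C_\e\|Q\|_{L^2(\mu)}^2$ on $\PP_L$. The corresponding least squares operators are uniformly bounded from $C(M)$ to $L^2(\mu)$. See \cite{BSU} for this type of construction.

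For $d=1$ the answer to our question is the opposite one. P.~Erd\H os and P.~Tur\'an \cite{ET} proved in 1937 that interpolation at the zeros of the orthogonal polynomials of $\mu$ converges in $L^2(\mu)$ for every continuous function. There is also a positive result in two variables: on the square, interpolation at the Padua points converges in the mean with respect to the Chebyshev weight \cite{BDVX}. Thus Theorem~\ref{teo1} depends on the geometry of $M$.

The argument of Erd\H os and Tur\'an needs a positive quadrature of degree $2L$ with $N_L$ nodes. On $\Sp^d$, with the surface measure, there is none for $L\ge3$. I.~H.~Sloan \cite{Sl} introduced hyperinterpolation, which keeps the convergence in $L^2$ at the price of more nodes. This left open whether true interpolation converges in the mean for some other choice of points; see \cite{WS} for the search for good points on $\Sp^2$. To our knowledge the question was open on the three sets $M$, for every $d\ge2$.

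Our starting point is the work of J.~Marzo \cite{M}, which contains two ideas. The first is to adapt H.~Landau's method \cite{Lan}, in which traces of concentration operators count degrees of freedom. This gives the critical density for Marcinkiewicz--Zygmund families on $\Sp^d$. The second is to average an interpolation projection over the rotation group. The result is the orthogonal projection onto $\PP_L$, and C.~Fefferman's theorem \cite{F} then excludes complete interpolating families for $p\ne2$. The orthogonal projection is bounded from $C(\Sp^d)$ to $L^2$, so this average cannot prove Theorem~\ref{teo1}. We rotate the nodes at random instead, and keep the whole random configuration.

The closest results are recent. J.~Ortega-Cerd\`a \cite{OC} and Z.~Wan \cite{Wan}, following work of G.~Kozma, S.~Nitzan and A.~Olevskii \cite{KNO}, proved that the ball has no Riesz basis of exponentials. X.~Huang \cite[Appendix E]{H} deduced, by a local limit, that \emph{two-sided} weighted $L^2$ Marcinkiewicz--Zygmund inequalities on the sphere require $(1+\e)N_L$ points. Corollary~\ref{corMZ} contains this statement. From \cite{OC} we take the use of a stationary system, and the idea of playing the constant function against the fact that a sphere meets its translates in null sets. An approximation by finitely many fixed vectors, in a different form from ours, appears in \cite{Wan}. Stationary systems were used to prove density theorems in \cite{ER}.

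These proofs of nonexistence use uniform upper and lower bounds. A bound from $C(M)$ to $L^1(\mu)$ gives much less. The nodes need not be separated, and we only get a one-sided inequality with two weights that are merely integrable. The new step is to apply Landau's count on a spherical shell of frequencies of small width $\delta$. The concentration operators of both weights have trace $O(\delta)$ there. They are therefore bounded, independently of $\delta$, once we discard a small proportion of the degrees of freedom of the shell.

The method gives no rate of divergence. It does not decide convergence in $L^p$ for $p<1$, or convergence in measure.

The paper is organized as follows. Section~\ref{SecSph} reduces the ball and the simplex to the sphere, and transplants band-limited functions to it. In section~\ref{SecConc} we compute the traces that we need. Section~\ref{SecGen} studies stationary sampling measures on $\R^d$, and in section~\ref{SecNo} we show that their density is never critical. In section~\ref{SecProofs} we prove the results above, by means of two lemmas that produce such a measure from a sequence of sampling operators.

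\section{Spherical Harmonics}\label{SecSph}

Let $\sigma$ be the surface measure on $\Sp^d$. Let $\Pi_n$ be the span of the spherical harmonics of degree at most $n$, and $\pi_n=\dim\Pi_n$. On the harmonics of degree $\ell$, the operator $-\Delta_{\Sp^d}$ is multiplication by $\ell(\ell+d-1)$; see \cite{SW}. If $B$ is the open unit ball of $\R^d$, then
\begin{equation}\label{weyl}
\lim_{n\to\infty}\frac{\pi_n}{n^d}=\frac2{d!}=\kappa\,\sigma(\Sp^d),\qquad\text{where }\kappa=\frac{|B|}{(2\pi)^d}.
\end{equation}

Each of our sets $M$ is the quotient of $\Sp^d$ by a group $G$ of sign changes of the coordinates $(v_0,\dots,v_d)$. Let $\varpi:\Sp^d\to M$ be the quotient map.
\begin{itemize}
\item For the sphere, $G$ is trivial, $\varpi$ is the identity, and we put $s=1$.
\item For the ball, $G$ changes the sign of $v_0$, $\varpi(v)=(v_1,\dots,v_d)$, and $s=1$.
\item For the simplex, $G$ contains all sign changes, $\varpi(v)=(v_1^2,\dots,v_d^2)$, and $s=2$.
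\end{itemize}
The map $Q\mapsto Q\circ\varpi$ identifies $\PP_L$ with the $G$-invariant elements of $\Pi_{sL}$. Since $N_L=\binom{L+d}{d}$ in the last two cases, we always have
\begin{equation}\label{count}
\lim_{L\to\infty}\frac{\#G\cdot N_L}{\pi_{sL}}=1.
\end{equation}
Outside the coordinate hyperplanes $\varpi$ is a local diffeomorphism. So there is a measurable function $0<\rho\le1$ on $\Sp^d$ such that
\begin{equation}\label{rho}
\int_{\Sp^d}|f\circ\varpi|\,\rho\,d\sigma\le\|f\|_{L^1(\mu)},\qquad f\in L^1(\mu).
\end{equation}

Fix a pole $e_0\in\Sp^d$ and consider the charts $\varphi_n(x)=\exp_{e_0}(x/n)$, $|x|<n$. In these charts $\sigma$ becomes $n^{-d}J(x/n)\,dx$, where $J(x)=(\sin|x|/|x|)^{d-1}\le1$. If $dO$ is the Haar probability on $SO(d+1)$, $m$ is a finite measure on $\Sp^d$ and $\psi\ge0$, then
\begin{equation}\label{average}
\int_{SO(d+1)}\int_{\Sp^d}\psi(O^{-1}v)\,dm(v)\,dO=\frac{m(\Sp^d)}{\sigma(\Sp^d)}\int_{\Sp^d}\psi\,d\sigma.
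\end{equation}

We use the Fourier transform $\hat F(\xi)=\int F(x)e^{-ix\cdot\xi}dx$, and call $\supp\hat F$ the spectrum of $F$. Let $\SB$ be the space of Schwartz functions whose spectrum is a compact subset of $B$. Fix $\chi\in C_c^\infty(B)$ with $0\le\chi\le1$ and $\chi=1$ near the origin.

\begin{lemma}\label{transplant}
Let $F\in\SB$. Define $F_n$ on $\Sp^d$ by $F_n(\varphi_n(x))=\chi(x/n)F(x)$, and $F_n=0$ outside the chart. If $Q_n$ is the orthogonal projection of $F_n$ onto $\Pi_n$, then
$$n^d\|F_n-Q_n\|^2_{L^2(\sigma)}\to0.$$
\end{lemma}

\begin{proof}
Let the spectrum of $F$ lie in $\{|\xi|\le r\}$, with $r<1$. In the chart,
$$n^{-2}\Delta_{\Sp^d}=\sum a_{ij}(x/n)\partial_i\partial_j+n^{-1}\sum a_i(x/n)\partial_i,$$
with coefficients that are smooth on $\overline B$ and $a_{ij}(0)=\delta_{ij}$. The eigenvalues of $-\Delta_{\Sp^d}$ on $\Pi_n^\perp$ exceed $n^2$. So for every $k$, by dominated convergence,
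$$n^d\|F_n-Q_n\|_{L^2(\sigma)}^2\le n^d\|(n^{-2}\Delta_{\Sp^d})^kF_n\|_{L^2(\sigma)}^2\longrightarrow\|\Delta^kF\|_2^2\le r^{4k}\|F\|_2^2.$$
Now let $k\to\infty$.
\end{proof}

\section{Concentration Operators}\label{SecConc}

In sections \ref{SecConc} to \ref{SecNo}, $Y$ is a standard probability space with an ergodic measure preserving action $(T_x)_{x\in\R^d}$. We write $\E$ for the expectation and $I=[0,1)^d$.

A random Radon measure $m=(m_y)_{y\in Y}$ on $\R^d$ is \emph{stationary} if $m_{T_xy}(S)=m_y(S+x)$. Its \emph{intensity} is $\iota(m)=\E\,m(I)$. A function $b$ on $Y$ defines a \emph{field} $b(x)=b(T_xy)$; we usually omit $y$. We put
$$[b]_m^2=\E\int_I|b(x)|^2dm(x).$$
By stationarity, for every deterministic function $\psi$,
\begin{equation}\label{campbell}
\E\int|\psi(x)b(x)|^2dm(x)=[b]_m^2\int|\psi(x)|^2dx.
\end{equation}
A field is \emph{band-limited} if it is bounded and its realizations are continuous, with spectrum in a fixed compact set.

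Let $m,m'$ be stationary. A \emph{covariant operator} is a measurable, uniformly bounded family $A_y:L^2(m_y)\to L^2(m'_y)$ such that $A_{T_xy}$ is the conjugate of $A_y$ by the translation $f\mapsto f(\cdot+x)$. A \emph{covariant subspace} is the range of a covariant orthogonal projection. This is the usual setting of random operators, see \cite{LPV}. For $A\ge0$ let
$$\tau(A)=\E\tr(1_IA1_I).$$
For every covariant operator,
\begin{equation}\label{trace}
\tau(A^*A)=\sum_{k\in\mathbb Z^d}\E\|1_{I+k}A1_I\|_{HS}^2=\sum_{k\in\mathbb Z^d}\E\|1_IA1_{I-k}\|_{HS}^2=\tau(AA^*).
\end{equation}
We denote this quantity by $\|A\|_\tau^2$. The \emph{dimension} $\dim V$ of a covariant subspace is the trace of its projection. It is additive on orthogonal sums, and it vanishes only if $V=\{0\}$ almost surely. By \eqref{trace} and the polar decomposition,
\begin{equation}\label{rank}
\dim(\ker A)^\perp=\dim\overline{\operatorname{ran}A}.
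\end{equation}
Applied to $A$ multiplied on both sides by projections, this gives, for $\dim V<\infty$,
\begin{equation}\label{codim}
\dim\{f\in V: Af\perp V_1\}\ge\dim V-\dim V_1.
\end{equation}

For a bounded Borel set $S\subset\R^d$, let $PW_S\subset L^2(\R^d)$ be the space of functions whose Fourier transform vanishes outside $S$, and let $P_S$ be the projection onto it. Then $\dim PW_S=(2\pi)^{-d}|S|$.

Landau's concentration operator represents the quadratic form $\int_E|f|^2dx$ on $PW_S$. We need the forms $\int|f|^2dm$, which may be unbounded.

\begin{definition}
Let $V$ be a covariant subspace of $L^2(\R^d)$. A \textbf{form of trace} $\gamma$ on $V$ is an expression $q(f)=\sum_k\la A_kf,f\ra$, where the $A_k$ are countably many positive covariant operators on $V$ and $\sum_k\tau(A_k)=\gamma$.
\end{definition}

\begin{lemma}\label{traces}
Let $S$ be a bounded set, partitioned into finitely many Borel sets $S_i$. Let $b_i$ be band-limited fields, $\Phi=\sum_ib_iP_{S_i}$, and let $m$ be stationary with finite intensity. Then $\int|\Phi f|^2dm$ is a form on $PW_S$ of trace
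$$\sum_i[b_i]_m^2\dim PW_{S_i}.$$
If $m\le dx$, this holds for arbitrary bounded fields $b_i$.
\end{lemma}

\begin{proof}
Let $m_k$ be the restriction of $m$ to $\{x:k-1\le m(x+B)<k\}$. It is stationary, and it gives mass at most $k$ to every open ball of radius $1/2$. By the Plancherel--P\'olya inequality, $\Phi:PW_S\to L^2(m_k)$ is a covariant operator. Its kernel is $\sum_ib_i(x)k_i(x-x')$, where $k_i$ is the convolution kernel of $P_{S_i}$. The $k_i$ are orthogonal in $L^2(\R^d)$, and $\|k_i\|_2^2=\dim PW_{S_i}$. Therefore
$$\tau(\Phi^*\Phi)=\E\|1_I\Phi\|_{HS}^2=\sum_i[b_i]_{m_k}^2\dim PW_{S_i}.$$
Now add over $k$. If $m\le dx$, then $\Phi:PW_S\to L^2(m)$ is already bounded and the same computation applies.
\end{proof}

The next lemma is the estimate of the number of big eigenvalues.

\begin{lemma}\label{discard}
Let $q$ be a form of trace at most $\gamma<\infty$ on $V$, with $\dim V<\infty$. For every $\lambda>0$ there is a covariant subspace $V'\subset V$ such that
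$$\dim(V\ominus V')\le\frac{4\gamma}{\lambda},\qquad q(f)\le\lambda\|f\|_2^2\quad\text{for }f\in V'.$$
\end{lemma}

\begin{proof}
Grouping the terms of the series into finite blocks, we may assume that $\tau(A_k)\le4^{-k}\gamma$ for $k\ge0$. Let $V_k$ be the spectral subspace of $A_k$ for the interval $(2^{-k-1}\lambda,\infty)$. Then $\dim V_k\le2^{1-k}\gamma/\lambda$. Take as $V'$ the set of vectors of $V$ that are orthogonal to all the $V_k$, and use \eqref{codim}.
\end{proof}

Finally we consider the shells
$$\Gamma=\Gamma_\delta=\{\xi:1-2\delta\le|\xi|\le1+3\delta\}.$$
The following estimate is the only point where we need $d\ge2$.

\begin{proposition}\label{shell}
If $\beta$ is a bounded field and $\E\beta=0$, then $\|P_\Gamma\beta P_\Gamma\|_\tau^2=o(\delta)$ as $\delta\to0$.
\end{proposition}

\begin{proof}
By Bochner's theorem, $\E\,\beta(x)\overline{\beta(0)}=\int e^{ix\cdot\xi}d\sigma_\beta(\xi)$ for a finite measure $\sigma_\beta$. By ergodicity, $\sigma_\beta(\{0\})=|\E\beta|^2=0$.

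Left and right multiplication by $P_\Gamma$ are commuting orthogonal projections for the norm $\|\cdot\|_\tau$. Hence $\|P_\Gamma\beta P_\Gamma\|_\tau^2$ is the scalar product of $\beta P_\Gamma$ and $P_\Gamma\beta$. These operators have kernels $\beta(x)k(x-x')$ and $k(x-x')\beta(x')$, where $k$ is the convolution kernel of $P_\Gamma$. So
$$\|P_\Gamma\beta P_\Gamma\|_\tau^2=\int|k(x)|^2\,\E\,\beta(x)\overline{\beta(0)}\,dx=\frac1{(2\pi)^d}\int|\Gamma\cap(\Gamma-\xi)|\,d\sigma_\beta(\xi).$$
The last integrand is $O(\delta)$, uniformly in $\xi$. Fix $\xi\ne0$. If $\omega\in\Sp^{d-1}$, $r>0$ and $r\omega\in\Gamma\cap(\Gamma-\xi)$, then $\big||\omega+\xi|-1\big|\le6\delta$. As $\delta\to0$ these sets of directions decrease to $\{\omega:|\omega+\xi|=1\}$. This set lies in a hyperplane, so it is null in $\Sp^{d-1}$. Thus the integrand is $o(\delta)$ for each $\xi\ne0$, and dominated convergence finishes the proof.
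\end{proof}

\section{General results about stationary sampling measures}\label{SecGen}

\begin{definition}
A stationary measure $w$ of finite intensity is a \textbf{sampling measure} if there is an integrable function $W\ge1$ on $Y$ such that, almost surely,
\begin{equation}\label{sampling}
\int|F(x)|^2\frac{dx}{W(x)}\le\int|F(x)|^2dw(x)\qquad\text{for all }F\in\SB.
\end{equation}
Its \textbf{density} is $D(w)=\E\,\#(I\cap\supp w)$.
\end{definition}

We assume no upper inequality and no separation. By \eqref{campbell}, $\int(1+|x|)^{-d-1}dw<\infty$ almost surely, so Schwartz functions belong to $L^2(w)$. Inequality \eqref{sampling} extends to every $F\in L^2(\R^d)$ whose spectrum is a compact subset of $B$. To see this, apply it to $\psi(x/T)F(x)$, where $\psi\in\SB$ and $|\psi|\le\psi(0)=1$, and use Fatou's lemma as $T\to\infty$.

We first prove Landau's inequality in this setting, with the case of equality.

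\begin{proposition}\label{landau}
Every sampling measure has $D(w)\ge\kappa$. If $D(w)=\kappa$, then almost surely $\SB$ is dense in $L^2(w)$.
\end{proposition}

\begin{proof}
We may assume that $D(w)<\infty$. Then $\supp w$ is locally finite and $\dim L^2(w)=D(w)$. Let $V$ be the closure of $\SB$ in $L^2(w)$. By \eqref{sampling}, the map $F\mapsto W^{-1/2}F$ extends to a covariant contraction from $V$ to $L^2(\R^d)$. The closure of its range is the closure of $W^{-1/2}PW_B$. Multiplication by $W^{-1/2}$ is bounded and injective, so two applications of \eqref{rank} give
$$D(w)\ge\dim V\ge\dim PW_B=\kappa.$$
If $D(w)=\kappa$, then $\dim V^\perp=0$.
\end{proof}

At the critical density there are fields that almost vanish on the support of $w$. For $\omega\in\Sp^{d-1}$ and $\eta>0$, let $\CC(\omega,\eta)$ be the convex set of band-limited fields $b$ such that
$$\E b=1,\qquad[b]_w\le\eta,\qquad b\text{ has spectrum in }\{\xi:|\xi+\omega|\le1+\eta\}.$$
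We write $[b]_{1/W}^2=\E(|b|^2/W)$, and denote by $\mathfrak H$ the Hilbert space of functions on $Y$ with this norm. It is separable. Since $W$ is integrable, $b\mapsto\E b$ is continuous on $\mathfrak H$.

\begin{lemma}\label{vanishing}
Let $w$ be a sampling measure with $D(w)=\kappa$. For all $\omega\in\Sp^{d-1}$ and $0<\eta\le1$ there is $b\in\CC(\omega,\eta)$ with $[b]_{1/W}\le2+\iota(w)^{1/2}$.
\end{lemma}

\begin{proof}
Let $\phi(x)=e^{-|x|^2}$. Take a sequence in $\SB$ that starts with $0$ and is dense in the Schwartz topology. Among its first $k$ terms, let $F_y$ be the first one that is closest to $\phi$ in $L^2(w_y)$. By Proposition~\ref{landau} and dominated convergence, $\E\|\phi-F_y\|_{L^2(w_y)}^2$ is as small as we wish if $k$ is large.

For $t\in\R^d$ define $a_t(y)=\int F_{T_{-z}y}(z)e^{-it\cdot z}dz$. The corresponding field is
$$a_t(x)=\int F_{T_{x-z}y}(z)e^{-it\cdot z}dz=e^{-it\cdot x}\int F_{T_zy}(x-z)e^{it\cdot z}dz.$$
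Since $F_y$ takes finitely many values, $a_t$ is band-limited, with spectrum in a compact subset of $B-t$. Plancherel's theorem in the variable $t$, followed by stationarity, gives
\begin{align*}
\int[\hat\phi(t)-a_t]_w^2\,dt&=(2\pi)^d\,\E\int_I\int|\phi(x-z)-F_{T_zy}(x-z)|^2dz\,dw_y(x)\\
&=(2\pi)^d\,\E\|\phi-F_y\|^2_{L^2(w_y)}.
\end{align*}
The set $\{t:|t|>1,\ |t-\omega|<\eta\}$ has positive measure, and $\hat\phi$ is bounded below on it. So if $k$ is large it contains a point $t$ such that $a=a_t/\hat\phi(t)$ satisfies $[1-a]_w\le\eta$. The spectrum of $a$ omits the origin because $|t|>1$, and hence $\E a=0$. It follows that $b=1-a\in\CC(\omega,\eta)$.

Let $\psi\ne0$ be a Schwartz function with spectrum in a sufficiently small ball around the origin. Then $\psi(x)a(x)e^{it\cdot x}\in\SB$. We apply \eqref{sampling} to this function and take expectations. By \eqref{campbell},
$$[a]_{1/W}\le[a]_w\le\iota(w)^{1/2}+1.$$
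Since $[1]_{1/W}\le1$, the lemma follows.
\end{proof}

For most directions these fields can be taken close to a finite list that does not depend on $\eta$.

\begin{lemma}\label{finite}
Let $w$ be a sampling measure with $D(w)=\kappa$, and let $\e>0$. There are finitely many bounded fields $\beta_j$ with $\E\beta_j=1$, and closed sets $\Theta_j\subset\Sp^{d-1}$ whose union has at least half of the measure of $\Sp^{d-1}$, such that
\begin{equation}\label{close}
\text{for all }\omega\in\Theta_j\text{ and }\eta>0\text{ there is }b\in\CC(\omega,\eta)\text{ with }[b-\beta_j]_{1/W}<\e.
\end{equation}
\end{lemma}

\begin{proof}
Let $(\beta_j)_{j\ge1}$ be a sequence of bounded functions of mean one that is dense in the hyperplane $\{b\in\mathfrak H:\E b=1\}$. Let $\Theta_j$ be the largest set for which \eqref{close} holds. It is closed, because $\CC(\omega',\eta/2)\subset\CC(\omega,\eta)$ when $|\omega-\omega'|\le\eta/2$.

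Fix $\omega$. By Lemma~\ref{vanishing} there is a sequence $b_k\in\CC(\omega,1/k)$ that is bounded in $\mathfrak H$. A subsequence has a weak limit $b_\infty$, and $\E b_\infty=1$. By convexity, $b_\infty$ lies in the norm closure of $\CC(\omega,\eta)$ for every $\eta>0$. If $[b_\infty-\beta_j]_{1/W}<\e$, then $\omega\in\Theta_j$. Thus the sets $\Theta_j$ cover $\Sp^{d-1}$, and finitely many of them cover half of its measure.
\end{proof}

\section{There are no sampling measures of critical density}\label{SecNo}

We multiply functions with spectrum just inside the unit sphere by the fields of the previous section. The products almost vanish on $\supp w$, and very little of their spectrum leaves $B$. After discarding part of the degrees of freedom, this contradicts \eqref{sampling}.

\begin{theorem}\label{strict}
If $d\ge2$, every sampling measure has $D(w)>\kappa$.
\end{theorem}

\begin{proof}
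Otherwise $D(w)=\kappa$, by Proposition~\ref{landau}. Put
$$m=w+W\,dx,\qquad\lambda=400\,\iota(m),\qquad\e=\frac1{36\lambda^{3/2}}.$$
Observe that $1\le\lambda<\infty$. Take $\beta_j$ and $\Theta_j$ from Lemma~\ref{finite}. They stay fixed while we choose a small $\delta>0$.

Partition $\bigcup_j\Theta_j$ into finitely many nonempty Borel sets $\Omega_i$ of diameter at most $\delta/2$, each contained in some $\Theta_{j(i)}$. Pick $\omega_i\in\Omega_i$ and
$$b_i\in\CC\big(\omega_i,\min(\e,\delta/2)\big)\qquad\text{with}\qquad[b_i-\beta_{j(i)}]_{1/W}<\e.$$
Define
$$S_i=\{r\omega:\omega\in\Omega_i,\ 1-2\delta\le r\le1-\delta\},\qquad S=\bigcup_iS_i\subset\Gamma,$$
$$\Phi=\sum_ib_iP_{S_i},\qquad\Phi_0=\sum_i\beta_{j(i)}P_{S_i}.$$
Let $\Delta=\dim PW_S$. It is comparable to $\delta$, and $\dim PW_\Gamma\le11\Delta$ for small $\delta$. Since $|\xi-\omega_i|\le5\delta/2$ on $S_i$, every function $\Phi f$ has spectrum in $\{|\xi|\le1+3\delta\}$.

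Consider on $PW_S$ the form
$$q(f)=\|P_\Gamma\Phi_0f-f\|_2^2+\int|(\Phi-\Phi_0)f|^2\frac{dx}W+\int|\Phi f|^2dw.$$
By Lemma~\ref{traces}, each of the last two terms has trace at most $\e^2\Delta$. Grouping the indices $i$ according to $j(i)$, we get
$$\|P_\Gamma\Phi_0-P_S\|_\tau\le\sum_j\|P_\Gamma(\beta_j-1)P_\Gamma\|_\tau.$$
The right side is $o(\delta^{1/2})$ by Proposition~\ref{shell}. So we can fix $\delta$ such that $q$ has trace at most $3\e^2\Delta$. Lemma~\ref{discard} gives a covariant subspace $V_0\subset PW_S$ with
\begin{equation}\label{V0}
\dim V_0\ge\tfrac34\Delta,\qquad q(f)\le(7\e)^2\|f\|_2^2\quad\text{for }f\in V_0.
\end{equation}

By Lemma~\ref{traces} again, the form $\int|g|^2dm$ on $PW_\Gamma$ has trace at most $11\,\iota(m)\Delta$. Lemma~\ref{discard} gives a covariant subspace $V\subset PW_\Gamma$ with
\begin{equation}\label{V}
\dim(PW_\Gamma\ominus V)\le\tfrac18\Delta,\qquad\int|g|^2dw+\int|g|^2W\,dx\le\lambda\|g\|_2^2\quad\text{for }g\in V.
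\end{equation}

Let $\Gamma^+=\{1-\delta/2<|\xi|\le1+3\delta\}$, a subset of $\Gamma$ that is disjoint from $S$. We impose on $f\in V_0$ the three conditions
\begin{equation}\label{three}
f\in V,\qquad P_\Gamma(\Phi-\Phi_0)f\in V,\qquad P_{\Gamma^+}\Phi f\in V.
\end{equation}
By \eqref{codim}, they define a subspace of dimension at least $\frac34\Delta-\frac38\Delta>0$. Hence there is a realization for which \eqref{sampling} holds and some $f\in V_0$ with $\|f\|_2=1$ satisfies \eqref{three}. We fix both.

Let $g=P_\Gamma(\Phi-\Phi_0)f$. By Schwarz's inequality, \eqref{V0} and \eqref{V},
$$\|g\|_2^2=\la(\Phi-\Phi_0)f,g\ra\le\Big(\int|(\Phi-\Phi_0)f|^2\frac{dx}W\Big)^{1/2}\Big(\int|g|^2W\,dx\Big)^{1/2}\le7\e\lambda^{1/2}\|g\|_2.$$
Therefore $h=P_\Gamma\Phi f-f=(P_\Gamma\Phi_0f-f)+g$ satisfies
$$\|h\|_2\le14\e\lambda^{1/2}.$$

Now let $F=\Phi f-P_{\Gamma^+}\Phi f$. Its spectrum lies in $\{|\xi|\le1-\delta/2\}$, so \eqref{sampling} applies to it. We have $P_{\Gamma^+}\Phi f=P_{\Gamma^+}h$, and this function belongs to $V$. Thus
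$$\Big(\int|F|^2\frac{dx}W\Big)^{1/2}\le\|\Phi f\|_{L^2(w)}+\|P_{\Gamma^+}h\|_{L^2(w)}\le7\e+\lambda^{1/2}\|h\|_2\le21\e\lambda.$$
Since $f\in V$, Schwarz's inequality gives $|\la F,f\ra|\le21\e\lambda^{3/2}$. On the other hand,
$$\la F,f\ra=\la\Phi f,f\ra=1+\la h,f\ra.$$
We conclude that $1\le35\e\lambda^{3/2}$, contrary to the choice of $\e$.
\end{proof}

\section{Proofs}\label{SecProofs}

Two lemmas connect sampling operators with Theorem~\ref{strict}. We keep the notation of section~\ref{SecSph}, and write $Q^G=\sum_{g\in G}Q\circ g$.

\begin{lemma}\label{lema1}
Let $R$ be a sampling operator of degree $L$ on $Z$, of norm at most $K$. Put $n=sL$ and $X_n=\varpi^{-1}(Z)$. There are positive measures $w_n$ on $X_n$ and $u_n$ on $\Sp^d$, both of mass $\sigma(\Sp^d)$, such that
\begin{equation}\label{factor}
\Big|\int_{\Sp^d}Q^G\,\overline h\,\rho\,d\sigma\Big|\le K_1\|Q\|_{L^2(w_n)}\|h\|_{L^2(u_n)},\qquad Q\in\Pi_n,\ h\in C(\Sp^d).
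\end{equation}
The constant $K_1$ depends only on $K$ and $d$.
\end{lemma}

\begin{lemma}\label{lema2}
Suppose that, along a sequence $n\to\infty$, there are finite sets $X_n\subset\Sp^d$ and measures $w_n$ on $X_n$ and $u_n$ on $\Sp^d$, of mass $\sigma(\Sp^d)$, that satisfy \eqref{factor} with a fixed $K_1$. If $\#X_n/\pi_n\to\theta<\infty$, then on some ergodic system there is a sampling measure with $D(w)\le\theta\kappa$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{teo2}]
If the theorem fails for some $K$, there are sampling operators of norm at most $K$, on sets $Z_L$, with $\limsup\#Z_L/N_L\le1$ along a sequence $L\to\infty$. Apply Lemma~\ref{lema1} to each of them. Since $\#X_n\le\#G\cdot\#Z_L$, it follows from \eqref{count} that $\#X_n/\pi_n\to\theta\le1$ along a subsequence. Lemma~\ref{lema2} gives a sampling measure with $D(w)\le\kappa$. This contradicts Theorem~\ref{strict}.
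\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo1}]
The map $\Lambda_L$ is a sampling operator on $N_L$ points. By Theorem~\ref{teo2}, its norm exceeds any given $K$ for all large $L$. The rest follows from the Banach--Steinhaus theorem and the finiteness of $\mu$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corMZ}]
By the hypothesis, $\PP_L$ embeds in the weighted space $\ell^2(Z,w)$. Let $Rf\in\PP_L$ be the orthogonal projection of $f|_Z$ onto this subspace. Then $R$ is a sampling operator, and
$$\|Rf\|_{L^1(\mu)}\le K\|f\|_{\ell^2(Z,w)}\le K\|f\|_\infty.$$
So Theorem~\ref{teo2} applies.
\end{proof}

It remains to prove the two lemmas. For the first we use Grothendieck's theorem, see \cite[Section 2]{P}. It states that if $S_1,S_2$ are compact and $\Psi$ is a bounded bilinear form on $C(S_1)\times C(S_2)$, then there are probability measures $m_1,m_2$ on $S_1,S_2$ such that
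$$|\Psi(f,h)|\le K_{\rm Gr}\|\Psi\|\,\|f\|_{L^2(m_1)}\|h\|_{L^2(m_2)},$$
where $K_{\rm Gr}$ is an absolute constant.

\begin{proof}[Proof of Lemma~\ref{lema1}]
Every function on $Z$ has a continuous extension to $M$ with the same norm, so $R$ acts on $C(Z)$ with norm at most $K$. By \eqref{rho}, the form
$$\Psi(f,h)=\int_{\Sp^d}\big((Rf)\circ\varpi\big)\,h\,\rho\,d\sigma$$
has norm at most $K$ on $C(Z)\times C(\Sp^d)$. Take $m_1,m_2$ as above. Let $w_n$ be the $G$-invariant lift of $\sigma(\Sp^d)m_1$ to $X_n$, and let $u_n=\sigma(\Sp^d)m_2$. If $Q\in\Pi_n$, then $Q^G=f\circ\varpi$ for some $f\in\PP_L$, and $Rf=f$. Since $\|Q^G\|_{L^2(w_n)}\le\#G\,\|Q\|_{L^2(w_n)}$, we obtain \eqref{factor}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lema2}]
Choose $O\in SO(d+1)$ at random with the Haar measure. Let $\tilde w_n$, $\tilde u_n$ and $\nu_n$ be the pullbacks, under the chart $O\varphi_n$, of $n^dw_n$, $n^du_n$ and the counting measure of $X_n$. We regard them as measures on $\R^d$, and put $r_n=\rho(Oe_0)$. By \eqref{average},
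\begin{equation}\label{means}
\E\,\tilde w_n\le dx,\qquad\E\,\tilde u_n\le dx,\qquad\E\,\nu_n\le\frac{\#X_n}{\sigma(\Sp^d)n^d}\,dx.
\end{equation}
By \eqref{weyl}, the last coefficient tends to $\theta\kappa$.

Let $Y$ be the Polish space of quadruples formed by three Radon measures, with the vague topology, and a number in $[0,1]$. By \eqref{means} the laws of $(\tilde w_n,\tilde u_n,\nu_n,r_n)$ on $Y$ are tight. Along a subsequence they converge to the law of a quadruple $(w,u,\nu,r)$, and
$$\E\,w\le dx,\qquad\E\,u\le dx,\qquad\E\,\nu\le\theta\kappa\,dx.$$
The law of $r_n$ does not depend on $n$, so $r>0$ almost surely. Also, $\nu$ is almost surely integer valued with $\supp w\subset\supp\nu$. Indeed, this condition is vaguely closed: a closed ball of limit mass zero eventually has mass zero for integer valued measures.

We check that the limit law is invariant under translation of the three measures, with $r$ fixed. Given $z\in\R^d$, let $O_{n,z}$ be the rotation that moves $e_0$ to $\varphi_n(z)$ along the geodesic joining them, and fixes the orthogonal complement of its plane. Then $\varphi_n^{-1}O_{n,z}\varphi_n(x)\to x+z$ uniformly on compact sets. The law of our quadruple does not change when $O$ is replaced by $OO_{n,z}$. By \eqref{means}, the integrals of a function in $C_c(\R^d)$ against the new measures differ from its integrals against the translates of the old ones by $o(1)$ in $L^1(dO)$. The change in $r_n$ is also $o(1)$ in $L^1(dO)$, by the continuity of translations in $L^1(SO(d+1))$. The invariance follows.

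Next we pass to the limit in \eqref{factor}. Fix $F\in\SB$ and $h\in C_c^\infty(\R^d)$. Let $F_n,Q_n$ be as in Lemma~\ref{transplant}, and let $h_n=h\circ\varphi_n^{-1}$, extended by zero. We apply \eqref{factor} to $Q_n\circ O^{-1}$ and $h_n\circ O^{-1}$, and multiply by $n^d$.

On the left side we may replace $Q_n$ by $F_n$, with an error at most
$$\#G\cdot n^d\|F_n-Q_n\|_{L^2(\sigma)}\|h_n\|_{L^2(\sigma)}\to0.$$
The term of the sum over $G$ that corresponds to the identity becomes
$$\int\chi(x/n)F(x)\overline{h(x)}\,\rho(O\varphi_n(x))\,J(x/n)\,dx=r_n\int F\overline h\,dx+o(1)\qquad\text{in }L^1(dO).$$
The other terms are bounded by $\|F\|_\infty\|h\|_1$. They tend to zero for almost every $O$, because $F$ vanishes at infinity and $gOe_0\ne Oe_0$ for $g\ne1$.

On the right side, $n^{d/2}\|h_n\circ O^{-1}\|_{L^2(u_n)}=\|h\|_{L^2(\tilde u_n)}$. With $\chi_T=\chi(\cdot/T)$ we have
$$n^{d/2}\|Q_n\circ O^{-1}\|_{L^2(w_n)}\le\|\chi_TF\|_{L^2(\tilde w_n)}+\|(1-\chi_T)F\|_{L^2(\tilde w_n)}+\zeta_n,$$
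where $\zeta_n=n^{d/2}\|(Q_n-F_n)\circ O^{-1}\|_{L^2(w_n)}$. By \eqref{average} and Lemma~\ref{transplant}, $\E\zeta_n^2\to0$.

The function
$$\Xi_T=\min\Big\{1,\Big(r\Big|\int F\overline h\,dx\Big|-K_1\|\chi_TF\|_{L^2(w)}\|h\|_{L^2(u)}\Big)_+\Big\}$$
is bounded and continuous on $Y$. The estimates above, together with \eqref{means} and Schwarz's inequality, show that the limit law satisfies
$$\E\,\Xi_T\le K_1\|(1-\chi_T)F\|_2\|h\|_2.$$
Since $|\chi_TF|\le|F|$, letting $T\to\infty$ gives, almost surely,
\begin{equation}\label{limit}
r\Big|\int F\overline h\,dx\Big|\le K_1\|F\|_{L^2(w)}\|h\|_{L^2(u)}.
\end{equation}
Almost surely $\int(1+|x|)^{-d-1}d(w+u)<\infty$, and then both sides are continuous in the Schwartz topology. Using countable dense sets, we see that almost surely \eqref{limit} holds for all $F\in\SB$ and all Schwartz functions $h$.

Now decompose the limit law into ergodic components. We can choose a component on which all the almost sure statements above hold, $w$ and $u$ have finite intensity, and $\iota(\nu)\le\theta\kappa$. On this component $r$ is a positive constant, and $D(w)\le\iota(\nu)\le\theta\kappa$.

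Finally, take a real even Schwartz function $\psi$ with $\hat\psi=1$ on $B$. If $F\in\SB$ and $h\in C_c^\infty(\R^d)$, then
$$\int F\overline h\,dx=\int F\,\overline{\psi*h}\,dx,\qquad|\psi*h|^2\le\|\psi\|_1\,\big(|\psi|*|h|^2\big).$$
The field
$$W=1+r^{-2}K_1^2\|\psi\|_1\,(|\psi|*u)$$
is integrable. Applying \eqref{limit} to $\psi*h$ we get
$$\Big|\int F\overline h\,dx\Big|\le\|F\|_{L^2(w)}\Big(\int|h|^2W\,dx\Big)^{1/2}.$$
Letting $h$ tend to $F/W$ in $L^2(W\,dx)$, we obtain \eqref{sampling}. Thus $w$ is a sampling measure.
\end{proof}

\begin{thebibliography}{BDVX}

\bibitem[BSU]{BSU} F. Bartel, M. Sch\"afer, T. Ullrich, \emph{Constructive subsampling of finite frames with applications in optimal function recovery}, Appl. Comput. Harmon. Anal. 65 (2023), 209--248.

\bibitem[BSS]{BSS} J. Batson, D. A. Spielman, N. Srivastava, \emph{Twice-Ramanujan sparsifiers}, SIAM J. Comput. 41 (2012), 1704--1721.

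\bibitem[BDVX]{BDVX} L. Bos, S. De Marchi, M. Vianello, Y. Xu, \emph{Bivariate Lagrange interpolation at the Padua points: the ideal theory approach}, Numer. Math. 108 (2007), 43--57.

\bibitem[ER]{ER} U. Enstad, S. Raum, \emph{A dynamical approach to sampling and interpolation in unimodular groups}, arXiv:2207.05125.

\bibitem[ET]{ET} P. Erd\H os, P. Tur\'an, \emph{On interpolation I. Quadrature- and mean-convergence in the Lagrange-interpolation}, Ann. of Math. 38 (1937), 142--155.

\bibitem[F]{F} C. Fefferman, \emph{The multiplier problem for the ball}, Ann. of Math. 94 (1971), 330--336.

\bibitem[H]{H} X. Huang, \emph{Polynomial spaces are locally Paley--Wiener: spectral geometry and sampling redundancy}, arXiv:2611.25844.

\bibitem[KNO]{KNO} G. Kozma, S. Nitzan, A. Olevskii, \emph{A set with no Riesz basis of exponentials}, Rev. Mat. Iberoam. 39 (2023), 2007--2016.

\bibitem[L]{Lan} H. J. Landau, \emph{Necessary density conditions for sampling and interpolation of certain entire functions}, Acta Math. 117 (1967), 37--52.

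\bibitem[LPV]{LPV} D. Lenz, N. Peyerimhoff, I. Veseli\'c, \emph{Groupoids, von Neumann algebras and the integrated density of states}, Math. Phys. Anal. Geom. 10 (2007), 1--41.

\bibitem[M]{M} J. Marzo, \emph{Marcinkiewicz--Zygmund inequalities and interpolation by spherical harmonics}, J. Funct. Anal. 250 (2007), 559--587.

\bibitem[OC]{OC} J. Ortega-Cerd\`a, \emph{There are no Riesz bases of exponentials in balls and triangles}, arXiv:2609.18426.

\bibitem[P]{P} G. Pisier, \emph{Grothendieck's theorem, past and present}, Bull. Amer. Math. Soc. 49 (2012), 237--323.

\bibitem[S]{Sl} I. H. Sloan, \emph{Polynomial interpolation and hyperinterpolation over general regions}, J. Approx. Theory 83 (1995), 238--254.

\bibitem[SW]{SW} E. M. Stein, G. Weiss, \emph{Introduction to Fourier analysis on Euclidean spaces}, Princeton University Press, 1971.

\bibitem[W]{Wan} Z. Wan, \emph{Sets with no Riesz bases of exponentials}, arXiv:2609.16674.

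\bibitem[WS]{WS} R. S. Womersley, I. H. Sloan, \emph{How good can polynomial interpolation on the sphere be?}, Adv. Comput. Math. 14 (2001), 195--226.

\end{thebibliography}

\end{document}
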